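\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cP}{\mathcal P}\newcommand{\cW}{\mathcal W}\newcommand{\cB}{\mathcal B}
\newcommand{\fo}{\mathfrak o}\newcommand{\fm}{\mathfrak m}\newcommand{\bq}{\mathbf q}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\pos}{pos}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\End}{End}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Regular Jacquet--Rallis Orbital Integrals and Zeta Functions of Plane Curve Singularities}
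\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the ideals of given colength and given number of generators in a reduced curve singularity on a regular surface with residue field $\mathbb F_q$. The answer is a polynomial in $q$ which depends only on the combinatorics of the resolution. It follows that the Hodge--Deligne polynomials of the punctual Hilbert schemes of a complex plane curve singularity are topological invariants. We also evaluate a family of regular orbital integrals in the Jacquet--Rallis trace formula at the places of bad reduction, and the orbital integrals of Iwahori--Hecke functions on $\GL_n$, with no tameness assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The relative trace formula of Jacquet and Rallis \cite{JR} has been the main tool for the global Gan--Gross--Prasad conjecture for unitary groups since the work of Zhang \cite{Zh}. Its singular geometric terms are defined by truncation. Lu \cite{Lu} showed that, if the test function has regular support at one place, each such term on the general linear side is a finite sum of Euler products of \emph{regular orbital integrals}. He computed the Euler factor of the unit function at the places where the orbit has good reduction. We are interested in the other places.

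Let $F$ be a non-archimedean local field with ring of integers $\fo$, uniformizer $\varpi$ and residue cardinality $q$. In the infinitesimal trace formula, $\GL_n$ acts on triples made of a matrix, a vector and a covector. Let $X=(A,v,0)$, where $A\in\mathfrak{gl}_n(\fo)$ and $\fo[A]v=\fo^n$. For an unramified unitary character $\chi$ of $F^\times$, the regular orbital integral of the unit function is
\begin{equation}\label{eq:IX}
I_X(\chi,s)=\int_{\GL_n(F)}1_{\mathfrak{gl}_n(\fo)}(g^{-1}Ag)\,1_{\fo^n}(g^{-1}v)\,\chi(\det g)\,|\det g|^s\,dg,
\end{equation}
where $\GL_n(\fo)$ has volume $1$. This is the zeta function of the order $\fo[A]$, which is a curve on the surface $\Spec\fo[T]$. To evaluate it is to count ideals in curve singularities. In this article we treat this counting problem for every curve on every regular surface with finite residue field.

\subsection{Results on curve singularities}
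Let $\cO$ be a complete regular local ring of dimension two, with maximal ideal $\fm$ and finite residue field $k$ of cardinality $q$. It may have equal or mixed characteristic. Let $f\in\fm$ be non-zero and square-free. Put $R=\cO/(f)$ and $C=\Spec R$, and define
\[
Z_C(a,t)=\sum_{I\subset R}a^{g(I)}\,t^{\ell(R/I)}.
\]
Here $I$ runs through the ideals of finite colength and $g(I)$ is the minimal number of generators of $I$. The \emph{type} of $C$ is its tree of infinitely near points, labelled by multiplicities, proximity relations and residue degrees (Subsection~\ref{ss:type}). It determines the residue degrees $d_1,\dots,d_b$ of the branches of $C$.

\begin{theorem}[See Theorem~\ref{thm:main}]\label{thm:A}
For each type $\tau$ there is a polynomial $P_\tau\in\Q[\bq,a,t]$ such that
\[
Z_C(a,t)=\frac{P_\tau(q,a,t)}{\prod_{i=1}^b(1-t^{d_i})}
\]
for every $\cO$ and every curve $C$ of type $\tau$. It is computed from $\tau$ by a finite algorithm.
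\end{theorem}

Now let $C$ be a reduced complex plane curve germ with $b$ branches. Its type $\tau$ is equivalent to its embedded topological type \cite{Ca}. Let $H^l_g(C)$ be the locus of ideals with $g$ generators in the punctual Hilbert scheme of $l$ points on $C$. Write $E(\,\cdot\,;u,v)$ for the Hodge--Deligne polynomial.

\begin{theorem}\label{thm:B}
We have
\[
\sum_{l,g}a^gt^l\,E\bigl(H^l_g(C);u,v\bigr)=\frac{P_\tau(uv,a,t)}{(1-t)^b}.
\]
In particular $E(H^l_g(C);u,v)$ is a polynomial in $uv$ which depends only on the topological type of $C$.
\end{theorem}

\subsection{Results on orbital integrals}
We return to \eqref{eq:IX}. Suppose that the characteristic polynomial $Q$ of $A$ is separable. The curve $Q=0$ in $\Spec\fo[T]$ has finitely many closed points $p$. Let $\tau_p$ be its type at $p$, and let $\deg p$ be the residue degree of $p$. Write $F[A]=\prod_iF_i$ as a product of fields, and put $L_X(\chi,s)=\prod_iL(-s,\chi^{-1}\circ\mathrm{Nm}_{F_i/F})$. This is the normalizing factor of \cite{Lu}.

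\begin{theorem}\label{thm:C}
For $\mathrm{Re}(s)<0$ and $t=\chi(\varpi)^{-1}q^{s}$, we have
\[
I_X(\chi,s)=L_X(\chi,s)\prod_pP_{\tau_p}\bigl(q^{\deg p},1,t^{\deg p}\bigr).
\]
\end{theorem}

Inseparable $Q$ are treated in Remark~\ref{rem:nonreduced}.

The method also applies to ordinary orbital integrals. Let $\mathcal I\subset\GL_n(F)$ be an Iwahori subgroup. Its double cosets are indexed by the bijections $w$ of $\Z$ with $w(a+n)=w(a)+n$. Let $\gamma\in\GL_n(F)$ be regular semisimple. Give volume $1$ to $\mathcal I$ and to the maximal compact subgroup of the centralizer of $\gamma$. Multiplying $\gamma$ and $\mathcal Iw\mathcal I$ by the same power of $\varpi$ does not change the orbital integral. So we may assume that $w(a)>a$ for all $a$, and that the characteristic polynomial $Q$ of $\gamma$ is congruent to $T^n$ modulo $\varpi$.

\begin{theorem}\label{thm:D}
The orbital integral of $1_{\mathcal Iw\mathcal I}$ at $\gamma$ is a polynomial in $q$. This polynomial depends only on $w$ and on the type of the curve $Q(y)=0$ in $\Spec\fo[[y]]$ together with the two axes $\varpi=0$ and $y=0$.
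\end{theorem}

\subsection{Remarks}
Oblomkov, Rasmussen and Shende \cite{ORS} conjecture that the weight polynomials of the nested Hilbert schemes of $C$ compute the Khovanov--Rozansky homology of its link. These weight polynomials are obtained from those of the $H^l_g(C)$ by multiplying by Gaussian binomial coefficients and summing. So Theorem~\ref{thm:B} proves the topological invariance which their conjecture predicts. Cherednik \cite{Ch} conjectures that such point counts are polynomial in $q$, are topological invariants, and agree with the superpolynomials of double affine Hecke algebras. We prove the polynomiality and the invariance for $Z_C$. We do not identify $P_\tau$ with link homology or with Cherednik's superpolynomials.

The Euler characteristics of these Hilbert schemes were determined by Maulik \cite{Mau}. To our knowledge the finer statement was known only for special families, such as the curves $y^n=x^m$ with $m,n$ coprime \cite{ORS}; see also \cite{KTr}. More is known at $t=1$, where the zeta function gives an ordinary orbital integral by a theorem of Yun \cite{Yun}. For tamely ramified elements, Waldspurger \cite{Wa} gave an algorithm for such integrals, and Kivinen and Tsai \cite{KT} obtained closed formulas and polynomiality. Theorem~\ref{thm:A} keeps the variable $t$, and all our results allow wild ramification.

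We count periodic chains of lattices in a given relative position. Without the vector $v$, cyclic shifts in the affine Hecke algebra reduce such counts to elements of minimal length. This is the method of He and Nie \cite{HN,He}, and we borrow their idea of minimizing a displacement function. The vector marks one lattice of the chain, and the cyclic shift at that lattice is no longer valid. We replace it by the relation \eqref{eq:R3}, and show by a constrained minimization that the reduction still goes through.

The article is organized as follows. Section~\ref{s:prelim} fixes the notation. In Section~\ref{s:red} we reduce to straight elements. In Section~\ref{s:descent} we express the count for a straight element through the strict transforms of the curve. The theorems are proved in Section~\ref{s:proofs}. The appendix contains a statement over finite fields which is used in Section~\ref{s:descent}.

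\section{Preliminaries}\label{s:prelim}

\subsection{General notation}\label{ss:notation}
\begin{itemize}
\item A \emph{curve} is a pair $(\cO,f)$ as in the introduction, and $\ell$ denotes length over $\cO$. Let $K$ be the total ring of fractions of $R$. It is a product of local fields, one for each branch. Let $\widetilde R$ be the normalization of $R$, and put $\delta=\ell(\widetilde R/R)$.
\item Let $\cQ\subset\Q(\bq)$ be the ring of rational functions with no pole at any prime power. A linear combination is \emph{universal} in some discrete data if its coefficients are the values at $\bq=q$ of elements of $\cQ[t^{\pm1}]$ which depend only on those data.
\item Consider a module of finite length over a discrete valuation ring with $q$ residues, with elementary divisors given by a partition $\lambda$ of $n$. Let $h_\alpha(\lambda)$ be the number of its filtrations by submodules with successive lengths $\alpha=(\alpha_1,\alpha_2,\dots)$. Let $e_\alpha(\lambda)$ be the number of those with semisimple quotients. Both are polynomials in $q$ depending only on $\alpha$ and $\lambda$. For each $q$, the matrices $(h_\alpha(\lambda))$ and $(e_\alpha(\lambda))$, with $\alpha$ and $\lambda$ running through the partitions of $n$, are invertible \cite[Chapter II, and Chapter III, \S3]{Mac}.
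\end{itemize}

\subsection{The type of a curve}\label{ss:type}
The \emph{points} of $C$ are defined recursively. The closed point $o$ is a point of $C$. If $p$ is a point of $C$, so is each point where the strict transform of $C$ meets the exceptional curve of the blow-up of $p$. The points form a rooted tree, whose infinite paths correspond to the branches.

\begin{definition}
The \emph{type} of $C$ is this tree, with each point $p$ labelled by its residue degree $\deg p$ over $k$, by the multiplicity $m_p$ of the strict transform at $p$, and by the set of earlier points whose exceptional curves have strict transforms passing through $p$.

Let $x\in\fm\setminus\fm^2$ be prime to $f$. The type of $(C,x)$ also records which points lie on the strict transform of $x=0$. If $\fm=(x,y)$ and $y$ is prime to $f$, the type of $(C,x,y)$ records the same for $y=0$ as well.
\end{definition}

By Noether's formulas, these types determine $\delta=\sum_p\deg p\cdot m_p(m_p-1)/2$ and the intersection numbers $\ell(R/xR)$ and $\ell(R/yR)$. Throughout we put
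\[
n=\ell(R/xR).
\]
Let $\nu(C,x)$ be the number of points of $C$ at which the strict transform of $C$ meets the reduced total transform of $x=0$ with multiplicity at least two. It is finite by embedded resolution, and it is determined by the type of $(C,x)$.

\begin{lemma}\label{lem:coord}
One can choose $x$ so that the type of $(C,x)$ depends only on the type of $C$. Given $x$, one can choose $y$ so that the type of $(C,x,y)$ depends only on the type of $(C,x)$.
\end{lemma}

\begin{proof}
We prove the second assertion. The first is proved in the same way, dropping the condition on $p_1$ below.

Call a sequence of successive infinitely near points $o=p_0,p_1,\dots,p_N$ \emph{smooth} if each $p_i$ has degree one and lies on at most one exceptional curve, and $p_1$ is not on $x=0$. Every smooth sequence lies on a curve $y=0$ with $\fm=(x,y)$. Indeed, if $y=0$ passes through $p_0,\dots,p_i$, then the $q$ possible points $p_{i+1}$ lie on the curves $y=cx^{i+1}$, where $c$ runs through representatives of $k$.

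If the tree of $C$ contains an infinite smooth sequence, stop it at a point $p_N$ of multiplicity one. Otherwise take a maximal smooth sequence $p_0,\dots,p_N$ in the tree. These choices can be made on the abstract labelled tree. In both cases the sequence extends by a point $p_{N+1}$ outside the tree; in the first case we use $q\ge2$. Let $y=0$ pass through $p_0,\dots,p_{N+1}$.
\end{proof}

\subsection{Toric modifications}\label{ss:toric}
Fix $(C,x,y)$. The \emph{slope} of a branch is the positive rational number $\mathrm{val}(y)/\mathrm{val}(x)$. Let $K_\sigma$ be the product of the factors of $K$ of slope $\sigma$. Write $\sigma=m/e$ in lowest terms, choose integers $i,j$ with $ie+jm=1$, and put
\begin{equation}\label{eq:toric}
u=y^ex^{-m},\quad \pi=x^iy^j,\qquad\text{so that}\qquad x=\pi^eu^{-j},\quad y=\pi^mu^{i}.
\end{equation}

Blow up repeatedly the crossing points of the total transform of $xy=0$. At some stage a component $E_\sigma$ appears along which $x$ and $y$ vanish to orders $e$ and $m$. The complement of the other components is $\Spec\cO[\pi,u^{\pm1}]$, and there $E_\sigma$ has the equation $\pi=0$. The branches of slope $\sigma$ are those which meet $E_\sigma$ in this open set. Let $\cP_\sigma$ be the finite set of points where they meet it, and let $\cP=\bigsqcup_\sigma\cP_\sigma$.

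For $p\in\cP_\sigma$, let $C_p=\Spec R_p$ be the completed strict transform of $C$ at $p$. The image of $\cO[\pi,u^{\pm1}]$ in $K_\sigma$ is the order
\begin{equation}\label{eq:Rsigma}
R_\sigma=\prod_{p\in\cP_\sigma}R_p.
\end{equation}
Let $n_p$ be the intersection number of the pair $(C_p,\pi)$. For each $p\in\cP$, the type of $(C,x,y)$ determines the slope, the degree of $p$ and the type of $(C_p,\pi)$. Moreover
\begin{equation}\label{eq:nu}
\nu(C_p,\pi)<\nu(C,x)\qquad\text{if } n\ge2,
\end{equation}
since $o$ is counted on the right and not on the left.

\subsection{Lattices and chains}
A \emph{lattice} is a finitely generated $R$-submodule $\Lambda\subset K$ which spans $K$. Put
\[
[\Lambda]=\ell\bigl(\Lambda/(\Lambda\cap\widetilde R)\bigr)-\ell\bigl(\widetilde R/(\Lambda\cap\widetilde R)\bigr).
\]
The quotient $\Lambda/x\Lambda$ has length $n$ over the discrete valuation ring $\cO/(x)$. Let $\lambda(\Lambda)$ be its partition of elementary divisors, and define
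\[
M_\lambda(C,x;t)=\sum_{\Lambda\ni1,\ \lambda(\Lambda)=\lambda}t^{[\Lambda]}\ \in\Z((t)).
\]
Since $R$ is Gorenstein, $I\mapsto\Lambda=(R:I)$ is a bijection from ideals of finite colength to lattices containing $1$, and $\ell(R/I)=\ell(\Lambda/R)=[\Lambda]+\delta$. Also $g(I)=\ell((\Lambda:\fm)/\Lambda)$. This is the length of the kernel of $y$ on $x^{-1}\Lambda/\Lambda$, hence the number $r(\lambda)$ of parts of $\lambda=\lambda(\Lambda)$. Therefore
\begin{equation}\label{eq:ZM}
Z_C(a,t)=t^\delta\sum_\lambda a^{r(\lambda)}M_\lambda(C,x;t).
\end{equation}

A \emph{chain} is a decreasing sequence of lattices $(\Lambda_i)_{i\in\Z}$ with simple quotients such that $\Lambda_{i+n}=x\Lambda_i$. Let $W$ be the group of bijections $w$ of $\Z$ with $w(a+n)=w(a)+n$. For two chains $L$ and $L'$, let $w(a)$ be the largest $j$ with $L'_a\subset L_j+L'_{a+1}$. By the Jordan--H\"older argument $w$ lies in $W$, and exchanging the two chains replaces $w$ by $w^{-1}$. We write $w=\pos(L,L')$. It is characterized by
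\begin{equation}\label{eq:pos}
\ell\bigl(L'_i/(L'_i\cap L_j)\bigr)=\#\{a\ge i: w(a)<j\}\qquad(i,j\in\Z).
\end{equation}

The \emph{position} of a chain $\Lambda_\bullet$ is $\pos(\Lambda_\bullet,y\Lambda_\bullet)$. For $w\in W$ and $j\in\Z$, define
\[
F_j(w)=\sum_{\Lambda_\bullet\text{ in position }w,\ \ 1\in\Lambda_j}t^{[\Lambda_j]}\ \in\Z((t)).
\]
We call $\Lambda_j$ the \emph{marked} lattice. Since $y\Lambda_a\subset\Lambda_{a+1}$, the series $F_j(w)$ vanishes unless $w$ is \emph{positive}, that is, $w(a)>a$ for all $a$. It also vanishes unless $\sum_{a=0}^{n-1}(w(a)-a)=n\,\ell(R/yR)$. Only finitely many $w$ satisfy both conditions.

\begin{lemma}\label{lem:MF}
The series $M_\lambda(C,x;t)$ is a linear combination of the $F_0(w)$, universal in $\lambda$ and $\ell(R/yR)$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a partition of $n$, with partial sums $0=a_0<a_1<\dots<a_r=n$. By \eqref{eq:pos}, the condition that $y\Lambda_{a_i}\subset\Lambda_{a_{i+1}}$ for all $i<r$ depends only on the position $w$ of the chain. Let $[m]_q!$ be the number of complete flags in $k^m$. Summing over the $w$ which satisfy the condition, we get
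\[
\sum_wF_0(w)=\prod_i[\alpha_i]_q!\ \sum_\lambda e_\alpha(\lambda)M_\lambda(C,x;t).
\]
Now invert the matrix $(e_\alpha(\lambda))$.
\end{proof}

\section{Local Theory I: Reduction to straight elements}\label{s:red}

Until Corollary~\ref{cor:red} we assume $n\ge2$. Let $s_i\in W$ exchange $i-1$ and $i$, together with their translates by $n\Z$. Let $|w|$ be the number of inversions of $w$ modulo translation. For $s=s_i$, we have $|ws|<|w|$ if and only if $w(i-1)>w(i)$, and $|sw|<|w|$ if and only if $w^{-1}(i-1)>w^{-1}(i)$.

We have $sw=ws$ if and only if $w$ maps $\{i-1,i\}$ to one of its translates by $n\Z$. Otherwise the double coset $\langle s\rangle w\langle s\rangle$ consists of four elements $z,sz,zs,szs$, of lengths $|z|,|z|+1,|z|+1,|z|+2$. Congruences below are modulo $n$.

\subsection{Three relations}

\begin{proposition}\label{prop:rel}
Let $s=s_i$, and let $z$ be the shortest element of a double coset with four elements. If $j\not\equiv i$, then
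\begin{equation}\label{eq:R1}
F_j(sz)=F_j(zs).
\end{equation}
Assume that $szs$ is positive. Then for $j\not\equiv i$,
\begin{equation}\label{eq:R2}
F_j(szs)=qF_j(z)+(q-1)F_j(sz),
\end{equation}
and for $j\equiv i$,
\begin{equation}\label{eq:R3}
\begin{split}
F_j(szs)={}&t^{-1}\bigl(F_{j-1}(z)+F_{j-1}(sz)\bigr)+qt\bigl(F_{j+1}(z)+F_{j+1}(sz)\bigr)\\
&-F_j(z)-F_j(sz)-F_j(zs).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Group the chains into \emph{pencils}: two chains lie in the same pencil if they agree at all indices not congruent to $i$. Since $x\Lambda_{i-1}\subset\Lambda_{i+1}$, a pencil has $q+1$ members if $y$ kills $\Lambda_{i-1}/\Lambda_{i+1}$, and one member otherwise.

Let $L$ and $L'$ run through one pencil, and put $w=\pos(L,yL')$. By \eqref{eq:pos}, changing $L'$ can only replace $w$ by $ws$, and changing $L$ can only replace $w$ by $sw$. So $w$ stays in one double coset. We consider the pencils for which this is the double coset of $z$.

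Since $sz\ne zs$, there is an integer $c\not\equiv i$ with $z(i-1)<c\le z(i)$. For each $w$ in the double coset, exactly one of $w(i-1)$ and $w(i)$ is less than $c$. By \eqref{eq:pos}, the lattice
\[
N=yL'_{i+1}+(yL'_{i-1}\cap L_c)
\]
has colength one in $yL'_{i-1}$. It depends only on the pencil. We have $w(i)\ge c$ if and only if $yL'_i=N$. Hence the pencil has a member $L^{\mathrm r}$ such that $|ws|>|w|$ if and only if $L'=L^{\mathrm r}$. Exchanging the two chains, we find a member $L^{\mathrm l}$ such that $|sw|>|w|$ if and only if $L=L^{\mathrm l}$.

Now take $L=L'$. There are two kinds of pencils.
\begin{itemize}
\item If $L^{\mathrm l}=L^{\mathrm r}$, one member is in position $z$ and all the others are in position $szs$.
\item If $L^{\mathrm l}\ne L^{\mathrm r}$, one member is in position $sz$, one is in position $zs$, and the remaining $q-1$ are in position $szs$.
\end{itemize}
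For $j\not\equiv i$ the marked lattice is constant on each pencil. This gives \eqref{eq:R1}.

Suppose that one of our pencils has a single member. That member is in position $z$, and $y\Lambda_{i-1}\not\subset\Lambda_{i+1}$. By \eqref{eq:pos} and the positivity of $z$, we get $z(i-1)=i$. Then $szs(i)=i-1$, so $szs$ is not positive. Thus, if $szs$ is positive, all our pencils have $q+1$ members. This gives \eqref{eq:R2}.

Finally let $j\equiv i$. The number of members of a pencil with $1\in\Lambda_j$ is
\[
1_{\Lambda_{j-1}}(1)+q\,1_{\Lambda_{j+1}}(1),
\]
and $[\Lambda_j]=[\Lambda_{j-1}]-1=[\Lambda_{j+1}]+1$. Each pencil has exactly one member in position $z$ or $sz$. So the sum of $F_j$ over the double coset equals the first line on the right of \eqref{eq:R3}.
\end{proof}

\subsection{Straightening with a marked lattice}
A \emph{height} is a weakly increasing function $\rho:\Z\to\R$ with $\rho(a+n)=\rho(a)+1$. Given $w\in W$, we put $d(a)=\rho(wa)-\rho(a)$. This function has period $n$.

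\begin{definition}
The element $w$ is \emph{straight} if there is a height for which $d(wa)=d(a)$ for all $a$.
\end{definition}

This is weaker than the notion with the same name in \cite{HN}. For example, every permutation of $\{0,\dots,n-1\}$ is straight in our sense. If $w$ is positive and straight, the values of $d$ are positive rational numbers.

\begin{lemma}\label{lem:straight}
Fix $j\in\Z$ and $w_0\in W$. Let $\cW$ be the set of elements obtained from $w_0$ by successive length-preserving conjugations by reflections $s_i$ with $i\not\equiv j$. Then $\cW$ contains either a straight element, or an element $w$ with $|s_iws_i|=|w|-2$ for some $i\in\Z$.
\end{lemma}

\begin{proof}
Assume that the second alternative fails. Then the following holds.
\begin{itemize}
\item[$(*)$] If $w\in\cW$, $i\not\equiv j$, and either $w(i-1)>w(i)$ or $w^{-1}(i-1)>w^{-1}(i)$, then $s_iws_i\in\cW$.
\end{itemize}
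The set $\cW$ is finite, and the heights with $\rho(0)=0$ form a compact set. Choose $w\in\cW$ and a height $\rho$ which minimize $\sum_{a=0}^{n-1}d(a)^2$. Put
\[
\phi(a)=d(a)-d(w^{-1}a)=\rho(wa)+\rho(w^{-1}a)-2\rho(a).
\]
We will show that $\phi=0$, which means that $w$ is straight.

Call $i$ a \emph{tie} if $\rho(i-1)=\rho(i)$. Join $i-1$ to $i$ whenever $i$ is a tie and $i\not\equiv j$. This divides $\Z$ into finite intervals, which we call \emph{blocks}. If $i-1$ and $i$ lie in one block, then $\rho\circ s_i=\rho$. So conjugating $w$ by $s_i$ preserves $\sum d(a)^2$, and composes the functions $\rho\circ w$, $\rho\circ w^{-1}$ and $\phi$ with $s_i$. If $\phi(i-1)>\phi(i)$, this conjugation stays in $\cW$ by $(*)$. We may therefore assume that $\phi$ is weakly increasing on each block.

The derivative of $\sum d^2$ with respect to $\rho(a)$ is $-2\phi(a)$. If a block starts at $a$ and $a$ is not a tie, we may lower $\rho$ slightly on $a+n\Z$. By minimality $\phi(a)\ge0$, so $\phi\ge0$ on the block. Likewise, if a block ends at $a$ and $a+1$ is not a tie, then $\phi\le0$ on the block. If $j$ is not a tie, we conclude that $\phi=0$.

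Suppose that $j$ is a tie. Let $B_-$ be the block ending at $j-1$, and let $B_+$ be the block starting at $j$. They are not translates of each other, since $\rho$ is not constant. The previous paragraph shows that $\phi\ge0$ on $B_-$, that $\phi\le0$ on $B_+$, and that $\phi=0$ outside the translates of $B_-\cup B_+$.

Assume that $\phi\ne0$. Then $d$ is not constant on some cycle of $w$ in $\Z/n\Z$. Choose a real number $\sigma$ which is not a value of $d$ and lies between two of its values on this cycle. Going around the cycle, $d$ crosses $\sigma$ in both directions. So there are $a\in B_-$ and $a'\in B_+$ with
\[
d(w^{-1}a)<\sigma<d(a),\qquad d(w^{-1}a')>\sigma>d(a').
\]
Put $c=\rho(j)$. Call $b\in B_-$ \emph{high} if $\rho(wb)>c+\sigma$ and $\rho(w^{-1}b)>c-\sigma$. Call $b\in B_+$ \emph{low} if both reverse strict inequalities hold. Then $a$ is high and $a'$ is low.

If $b<j-1$ is high and $b+1$ is not, then $(*)$ applies to $s_{b+1}$. After this conjugation $b+1$ is high, and the low elements are unchanged. So we can arrange that $j-1$ is high. In the same way we can arrange that $j$ is low.

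Now $w(j-1)>w(j)$ and $w^{-1}(j-1)>w^{-1}(j)$. Also $\rho(w(j-1))\ne\rho(w(j))$, so $w$ does not map $\{j-1,j\}$ to a translate of itself. Hence $|s_jws_j|=|w|-2$, contrary to our assumption.
\end{proof}

\begin{corollary}\label{cor:red}
Let $n\ge1$. Each $F_j(w)$ is a linear combination of series $F_{j'}(w')$ with $w'$ positive and straight. The coefficients lie in $\Z[q,t^{\pm1}]$ and are universal in $(w,j)$.
\end{corollary}

\begin{proof}
If $n=1$, every element is straight. Let $n\ge2$, and argue by induction on $|w|$. By \eqref{eq:R1}, $F_j$ is constant on the set $\cW$ attached to $w$. If $\cW$ contains an element which is not positive, then $F_j(w)=0$. If $\cW$ contains a positive straight element, we are done. In the remaining case, Lemma~\ref{lem:straight} gives an element of $\cW$ to which \eqref{eq:R2} or \eqref{eq:R3} applies, and all terms on the right are shorter.
\end{proof}

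\section{Local Theory II: Descent for straight elements}\label{s:descent}

Fix a positive straight element $w$, and a height $\rho$ as in the definition. For a chain $\Lambda_\bullet$ and $r\in\R$, let $\Lambda^r$ (resp.\ $\Lambda^{r+}$) be $\Lambda_a$ for the least $a$ with $\rho(a)\ge r$ (resp.\ $\rho(a)>r$). Put
\[
V^r=\Lambda^r/\Lambda^{r+},\qquad I_r=\rho^{-1}(r).
\]
The chain induces a complete flag on $V^r$, indexed by $I_r$. We have $x\Lambda^r=\Lambda^{r+1}$.

\subsection{Separation of the slopes}
Let $A_\sigma=\{a\in\Z:d(a)=\sigma\}$. This set is stable under $w$ and under translation by $n\Z$. Let $X_\sigma$ be the set of chains in $K_\sigma$ which are indexed by $A_\sigma$, satisfy $\Lambda_{a+n}=x\Lambda_a$, and are in position $w|_{A_\sigma}$. By \eqref{eq:toric} and \eqref{eq:Rsigma}, it is empty unless
\begin{equation}\label{eq:match}
\#(A_\sigma/n\Z)=e\sum_{p\in\cP_\sigma}\deg p\cdot n_p,
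\end{equation}
where $e$ is the denominator of $\sigma$. If both sides vanish, we let $X_\sigma$ be a point.

Given $\Lambda_\sigma\in X_\sigma$ for all $\sigma$, put $\Lambda_a=\bigoplus_\sigma\Lambda_{\sigma,a_\sigma}$, where $a_\sigma$ is the least element of $A_\sigma$ with $a_\sigma\ge a$. Both sides of \eqref{eq:pos} are additive, so this is a chain in position $w$.

\begin{lemma}\label{lem:split}
This construction is a bijection from $\prod_\sigma X_\sigma$ onto the set of chains in position $w$.
\end{lemma}

\begin{proof}
Let $\Lambda_\bullet$ be in position $w$, and let $\sigma=m/e$ be the least value of $d$. It is enough to show that each $\Lambda_a$ is stable under the projection onto $K_\sigma$, and that $\Lambda_a/\Lambda_{a+1}$ comes from $K_\sigma$ exactly when $a\in A_\sigma$. We can then repeat the argument on the complementary factor of $K$.

By \eqref{eq:pos}, we have $y\Lambda^r\subset\Lambda^{r+\sigma}$ and $y\Lambda^{r+}\subset\Lambda^{(r+\sigma)+}$. So each $V^r$ is a $k$-vector space, and $y$ induces maps $\bar y:V^r\to V^{r+\sigma}$. Let $S^r\subset V^r$ be the image of $\bar y:V^{r-\sigma}\to V^r$, and let $N^r\subset V^r$ be the kernel of $\bar y$.

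For $i\in I_r$, formula \eqref{eq:pos} shows that the rank of $\bar y$ on $\Lambda_i/\Lambda^{r+}$ is
\[
\#\{a\ge i:\rho(wa)\le r+\sigma\}=\#\{a\in I_r\cap A_\sigma:a\ge i\}.
\]
Hence the intersection of $N^r$ with the flag jumps exactly at the indices in $I_r\setminus A_\sigma$. Similarly, if $j\in I_r$ or $j-1\in I_r$, the image of $S^r$ in $\Lambda^r/\Lambda_j$ has dimension
\[
\#\{a:\rho(a)\ge r-\sigma,\ w(a)<j\}=\#\{b\in I_r\cap A_\sigma:b<j\}.
\]
Hence $S^r$ jumps exactly at the indices in $I_r\cap A_\sigma$. The two sets of jumps are complementary. Therefore $V^r=S^r\oplus N^r$, and each member of the flag is the sum of its intersections with $S^r$ and $N^r$. In particular $\bar y:S^r\to S^{r+\sigma}$ is bijective.

The element $u=y^ex^{-m}$ preserves every $\Lambda^r$, so it lies in $\widetilde R$. The residue fields are finite, so $u^{l!}$ converges, as $l\to\infty$, to the idempotent $\epsilon$ of $K_\sigma$. Thus $\epsilon$ preserves every $\Lambda^r$. On $V^r$, the element $u$ is bijective on $S^r$ and zero on $N^r$. So $\epsilon$ acts on $V^r$ as the projection onto $S^r$, and our claim follows.
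\end{proof}

\subsection{A single slope}

\begin{lemma}\label{lem:single}
Suppose that $K=K_\sigma$, that $d$ is constant equal to $\sigma=m/e$, and that \eqref{eq:match} holds. Then $F_j(w)$ is a linear combination of the products
\[
\prod_{p\in\cP_\sigma}M_{\lambda_p}(C_p,\pi;t^{\deg p}),
\]
universal in $w$, $j$ and the family $(\deg p,n_p)_p$.
\end{lemma}

\begin{proof}
The permutation $w$ maps $I_r$ bijectively onto $I_{r+\sigma}$. For a chain in position $w$, all the maps $\bar y$ are bijective by the previous proof. By Nakayama's lemma $y\Lambda^r=\Lambda^{r+\sigma}$. So \eqref{eq:toric} gives
\begin{equation}\label{eq:coarse}
u\Lambda^r=\Lambda^r,\qquad \pi\Lambda^r=\Lambda^{r+1/e},\qquad \dim_kV^r=\#I_r.
\end{equation}
In particular the $\Lambda^r$ are $R_\sigma$-modules.

Conversely, fix a decreasing family of $R_\sigma$-lattices $(\Lambda^r)$ satisfying \eqref{eq:coarse}. Since $\fm$ kills $V^r$, a chain refining this family is the same as a choice of complete flags $\mathcal F^r$ in the $k$-spaces $V^r$, with $\mathcal F^{r+1}=x\mathcal F^r$. The chain is in position $w$ if and only if, for each $r$, the flags $\mathcal F^{r+\sigma}$ and $y\mathcal F^r$ are in the relative position given by $w:I_r\to I_{r+\sigma}$.

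These conditions are independent for different classes of $r$ modulo $\frac1e\Z$. Choose one $r$ in each class with $I_r\ne\emptyset$, taking $r=\rho(j)$ in the class of $\rho(j)$. The numbers $r+i\sigma$, for $0\le i<e$, represent this class modulo $\Z$. Put $\mathcal G_i=y^{-i}\mathcal F^{r+i\sigma}$ for $0\le i\le e$. These are flags in $V^r$, consecutive ones are in prescribed relative positions, and $\mathcal G_e=u^{-1}\mathcal G_0$. Given $\mathcal G_0$, the number of choices of $\mathcal G_1,\dots,\mathcal G_{e-1}$ is a coefficient of a product in the finite Hecke algebra. It is a polynomial in $q$ depending only on $w$, $r$ and the relative position of $\mathcal G_0$ and $u^{-1}\mathcal G_0$.

For $r=\rho(j)$, the condition $1\in\Lambda_j$ says that $1\in\Lambda^r$ and that the image $v$ of $1$ in $V^r$ lies in a given member of $\mathcal G_0$. For the other classes we put $v=0$. So the factor contributed by each class is a universal combination of the functions $\Phi_{w',i}(u^{-1},v)$ of the appendix. By Proposition~\ref{prop:finite}, it is a universal combination of the functions $\Psi_{\alpha,\beta}(u^{-1},v)$. These count $u$-stable filtrations of $V^r$ with $v$ in a given member.

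The preimage of a $u$-stable subspace of $V^r$ is an $R_\sigma$-lattice. For $r=\rho(j)$, let $N_0$ be the preimage of the member which is required to contain $v$. The condition becomes $1\in N_0$, and $[N_0]-[\Lambda_j]$ is a constant determined by $w$, $j$ and $\beta$. The family $(\Lambda^r)$ and the stable filtrations together amount to one sequence of $R_\sigma$-lattices
\[
N_0\supset N_1\supset\dots\supset N_l=\pi N_0
\]
with prescribed successive lengths. Thus $F_j(w)$ is a universal combination of the sums of $t^{[N_0]}$ over such sequences with $1\in N_0$.

By \eqref{eq:Rsigma}, such a sequence is a direct sum of sequences of $R_p$-lattices. Lengths over $\cO$ are $\deg p$ times lengths over $R_p$. Once the lengths $\alpha^{(p)}$ at each $p$ are fixed, the sum factors as
\[
\prod_{p\in\cP_\sigma}\ \sum_{\lambda_p}h_{\alpha^{(p)}}(\lambda_p)\,M_{\lambda_p}(C_p,\pi;t^{\deg p}),
\]
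where $h_{\alpha^{(p)}}(\lambda_p)$ is evaluated at $q^{\deg p}$.
\end{proof}

\begin{proposition}\label{prop:rec}
For all $w\in W$ and $j\in\Z$, the series $F_j(w)$ is a linear combination of the products
\[
\prod_{p\in\cP}M_{\lambda_p}(C_p,\pi;t^{\deg p}),
\]
universal in $w$, $j$ and the family $(\sigma,\deg p,n_p)_{p\in\cP}$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:red} we may assume that $w$ is positive and straight. If \eqref{eq:match} fails for some $\sigma$, then $F_j(w)=0$ by Lemma~\ref{lem:split}. Otherwise that lemma writes $F_j(w)$ as a product over the slopes, since both the weight $t^{[\Lambda_j]}$ and the condition $1\in\Lambda_j$ factor. Apply Lemma~\ref{lem:single} to each factor.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{Curve singularities}
Put $D(t)=\prod_{i=1}^b(1-t^{d_i})$.

\begin{theorem}\label{thm:main}
We have the following assertions.
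\begin{enumerate}
\item $D(t)M_\lambda(C,x;t)$ is the value at $\bq=q$ of an element of $\Q[\bq,t^{\pm1}]$ which depends only on $\lambda$ and the type of $(C,x)$.
\item $D(t)F_j(w)$ is the value at $\bq=q$ of an element of $\Q[\bq,t^{\pm1}]$ which depends only on $w$, $j$ and the type of $(C,x,y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first prove (1) with $\cQ[t^{\pm1}]$ in place of $\Q[\bq,t^{\pm1}]$, by induction on $\nu(C,x)$. If $n=1$, then $R$ is a discrete valuation ring with uniformizer $x$, and $M_{(1)}=1/(1-t)$. Let $n\ge2$, and choose $y$ by Lemma~\ref{lem:coord}. By Lemma~\ref{lem:MF} and Proposition~\ref{prop:rec}, $M_\lambda$ is a combination of the products $\prod_pM_{\lambda_p}(C_p,\pi;t^{\deg p})$, universal in $\lambda$ and the type of $(C,x)$. By \eqref{eq:nu}, the induction hypothesis applies to each factor, with $q$ replaced by $q^{\deg p}$. The branches of $C$ are those of the curves $C_p$, so the denominators multiply to $D(t)$. This completes the induction. Proposition~\ref{prop:rec} now gives (2), again over $\cQ[t^{\pm1}]$.

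It remains to see that each coefficient $c\in\cQ$ is a polynomial. Let $r$ be prime to the degrees of all points of $C$. The unramified extension of $\cO$ of degree $r$ carries a curve of the same type, with residue cardinality $q^r$. Hence $c(q^r)\in\Z$ for infinitely many $r$. A rational function over $\Q$ which takes integer values at infinitely many integers is a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $x$ by Lemma~\ref{lem:coord}, and combine \eqref{eq:ZM} with Theorem~\ref{thm:main}(1). The coefficients of negative powers of $t$ vanish at infinitely many values of $\bq$, hence identically. Each step of the recursion is a finite computation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix $l$. Changing the equation $f$ by terms of high order affects neither $\tau$ nor $H^l_g(C)$, so we may assume that $f$ is a polynomial. The curve, its embedded resolution, the points which are blown up, and the variety $H^l_g(C)$ are all defined over a finitely generated subring $B\subset\C$. After localizing $B$, every homomorphism $B\to\mathbb F_q$ gives a reduced curve germ of type $\tau$. By Theorem~\ref{thm:A}, the corresponding fibre of $H^l_g(C)$ has $c(q)$ points, where $c$ is the coefficient of $a^gt^l$ in $P_\tau/(1-t)^b$. Katz's theorem \cite{Ka} states that a complex variety which has a model with this property has Hodge--Deligne polynomial $c(uv)$.
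\end{proof}

\begin{example}
Let $f=y^2-x^3$, so that $n=2$ and $\delta=1$. Write $w$ as $(w(0),w(1))$. The positive elements which can occur are $z=(3,4)$, the elements $(4,3)$ and $(2,5)$, and
\[
s_1zs_1=(5,2),\qquad s_0zs_0=(1,6).
\]
The elements $(4,3)$ and $(2,5)$ are straight with slopes $1$ and $2$, so they contribute nothing. The chains in position $z$ consist of $\widetilde R$-lattices, so $F_j(z)=1/(1-t)$ for all $j$. Relations \eqref{eq:R2} and \eqref{eq:R3} give
\[
F_0(5,2)=\frac q{1-t},\qquad F_0(1,6)=\frac{t^{-1}+qt-1}{1-t}.
\]
Here $M_{(2)}=F_0(1,6)$ and $(q+1)M_{(1,1)}=F_0(z)+F_0(5,2)$. Hence $P_\tau=a(1-t+\bq t^2)+a^2t$. At $a=1$ we recover the familiar numerator $1+qt^2$.
\end{example}

\subsection{Orbital integrals}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Identify $\fo^n$ with $\fo[A]=\fo[T]/(Q)$ by means of $v$. The cosets $g\GL_n(\fo)$ which contribute to \eqref{eq:IX} correspond to the $\fo[A]$-lattices $\Lambda=g\fo^n$ containing $1$. The contribution of $\Lambda$ is $t^{l}$, where $l$ is the length of $\Lambda/\fo[A]$ over $\fo$. The ring $\fo[A]$ is the product of its localizations at the points $p$. By duality, the factor at $p$ is the zeta function of the curve at $p$, evaluated at $(1,t^{\deg p})$. Apply Theorem~\ref{thm:A}. The denominators multiply to $\prod_i(1-t^{f_i})$, where $f_i$ is the residue degree of $F_i/F$. This is $L_X(\chi,s)^{-1}$.
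\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Take $\cO=\fo[[y]]$, $x=\varpi$ and $f=Q(y)$, and identify $F^n$ with $K$. Then $\GL_n(F)/\mathcal I$ is the set of periodic chains of $\fo$-lattices in $K$. Since $w$ is positive, \eqref{eq:pos} shows that the chains in position $w$ consist of $R$-lattices.

Let $\Gamma\subset K^\times$ be generated by uniformizers $\varpi_1,\dots,\varpi_b$ of the factors of $K$. Then $K^\times=\Gamma\times\widetilde R^\times$, so the orbital integral is the number of $\Gamma$-orbits of chains in position $w$. This number is finite: a lattice can be translated so that $\widetilde R\Lambda=\widetilde R$, and then it contains the conductor of $R$.

Fix such a chain. The set of $(a_i)\in\Z^b$ with $1\in\prod_i\varpi_i^{-a_i}\Lambda_0$ lies between two translates of $\Z_{\ge0}^b$. This translation adds $\sum_ia_id_i$ to $[\Lambda_0]$. So the contribution of each orbit to $D(t)F_0(w)$ tends to $1$ as $t\to1^-$. The orbital integral is therefore the value of $D(t)F_0(w)$ at $t=1$, and Theorem~\ref{thm:main}(2) applies.
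\end{proof}

\begin{remark}\label{rem:nonreduced}
Let $f$ be non-zero but not square-free. Each coefficient of $Z_C(a,t)$ is still a polynomial in $q$, determined by the type of the reduced curve and the multiplicities of its branches. To see this, choose $x$ by Lemma~\ref{lem:coord} for the reduced curve, and replace each primary factor $g^m$ of $f$ by $g\prod_{r=1}^{m-1}(g+x^{N+r})$. This does not change the terms of degree at most $N$ in $t$.

At a point far along the branch $g=0$, there are regular parameters $(\pi,g')$ with $g=\pi^\alpha g'$ and $x=\pi^\beta\cdot\text{unit}$, where $\alpha$ and $\beta$ are determined by the type. For large $M$, the curve $g+x^M=0$ has a smooth branch there, with contact $M\beta-\alpha$ with $g'=0$. It has no other branch, since it has the same intersection number with $x=0$ as $g=0$. So for large $N$ the new curve is reduced, and its type is determined by $N$ and the given data. Theorem~\ref{thm:A} applies to it. This evaluates \eqref{eq:IX}, as a power series in $t$, for arbitrary $Q$.
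\end{remark}

\appendix

\section{Flags and a vector over a finite field}

Let $V$ be a vector space of dimension $d$ over $\mathbb F_q$. Put $G=\GL(V)$, and let $\cB$ be the set of complete flags $V=\mathcal F_0\supset\dots\supset\mathcal F_d=0$. For $w\in S_d$ and $0\le i\le d$, define a function on $G\times V$ by
\[
\Phi_{w,i}(u,v)=\#\{\mathcal F\in\cB:\pos(\mathcal F,u\mathcal F)=w,\ v\in\mathcal F_i\}.
\]
A \emph{bipartition} of $d$ is a pair of partitions $(\alpha,\beta)$ with $|\alpha|+|\beta|=d$. Let $\Psi_{\alpha,\beta}(u,v)$ be the number of decreasing $u$-stable filtrations of $V$, with successive quotients of dimensions $\alpha_1,\alpha_2,\dots,\beta_1,\beta_2,\dots$, such that $v$ lies in the member of dimension $|\beta|$. Refining the filtrations to complete flags gives
\begin{equation}\label{eq:PsiPhi}
\prod_i[\alpha_i]_q!\prod_i[\beta_i]_q!\cdot\Psi_{\alpha,\beta}=\sum_{w\in S_\alpha\times S_\beta}\Phi_{w,|\alpha|},
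\end{equation}
where $S_\alpha\times S_\beta$ is the Young subgroup.

The next statement is close to the description of unipotent mirabolic character sheaves in \cite{FGT}. We give a direct proof. The triangularity in its second step is that of Achar and Henderson \cite{AH}.

\begin{proposition}\label{prop:finite}
We have $\Phi_{w,i}=\sum_{\alpha,\beta}c_{w,i}^{\alpha,\beta}(q)\,\Psi_{\alpha,\beta}$, where the $c_{w,i}^{\alpha,\beta}\in\cQ$ are independent of $q$.
\end{proposition}

\begin{proof}
\emph{Step 1: the span of the $\Phi_{w,i}$ has dimension at most the number of bipartitions of $d$.}
We can write $\Phi_{w,i}(u,v)$ as the trace of $u\circ T\circ m_i(v)$ on $\C[\cB]$. Here $T$ is a Hecke operator, and $m_i(v)$ is multiplication by the indicator function of the condition $v\in\mathcal F_i$. The map $v\mapsto T\circ m_i(v)$ is $G$-equivariant. The irreducible constituents $\pi_\lambda$ of $\C[\cB]$ are indexed by the partitions $\lambda$ of $d$. Taking partial traces over the multiplicity spaces, we get
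\[
\Phi_{w,i}(u,v)=\sum_\lambda\mathrm{tr}\bigl(\pi_\lambda(u)A_\lambda(v)\bigr)
\]
with equivariant maps $A_\lambda:V\to\End(\pi_\lambda)$. The space of such maps has dimension $1+\dim\End_P(\pi_\lambda)$, where $P$ is the stabilizer of a non-zero vector.

We use the branching rule of Thoma and Zelevinsky \cite[\S13]{Ze}. With a suitable labelling, $\pi_\lambda|_P$ is multiplicity free, and its constituents are indexed by the partitions $\mu\ne\lambda$ with $\lambda_1\ge\mu_1\ge\lambda_2\ge\mu_2\ge\cdots$. So the dimension of the span is at most the number of all interlacing pairs $(\lambda,\mu)$ with $|\lambda|=d$. Such pairs correspond to bipartitions of $d$: take $\lambda_i-\mu_i$ and $\mu_i-\lambda_{i+1}$ as the multiplicities of the part $i$ in the two partitions.

\emph{Step 2: the $\Psi_{\alpha,\beta}$ are linearly independent.}
Restrict to $u=1+z$ with $z$ nilpotent. Then
\[
\Psi_{\alpha,\beta}(u,v)=\sum_{\mu',\nu'}h_\beta(\mu')h_\alpha(\nu')\,\Theta_{\mu',\nu'}(z,v),
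\]
where $\Theta_{\mu',\nu'}$ counts the stable subspaces $U\ni v$ such that $z$ has Jordan type $\mu'$ on $U$ and $\nu'$ on $V/U$. The matrices $(h_\alpha(\lambda))$ are invertible, so it is enough to show that the $\Theta_{\mu',\nu'}$ are linearly independent.

For a bipartition $(\mu,\nu)$, consider the pair
\[
V=\bigoplus_i\bigl(\mathbb F_q[z]/z^{\mu_i+\nu_i}\bigr)e_i,\qquad v=\sum_iz^{\nu_i}e_i.
\]
The submodule generated by the $z^{\nu_i}e_i$ shows that $\Theta_{\mu,\nu}$ does not vanish at this pair. Suppose that $\Theta_{\mu',\nu'}$ does not vanish at it, and let $U$ be a subspace which it counts.

Let $S$ be the submodule generated by $e_1,\dots,e_r$. Both $S\cap U$ and the image of $S$ in $V/U$ have at most $r$ generators. Hence
\[
\sum_{i\le r}(\mu_i+\nu_i)=\dim S\le\sum_{i\le r}(\mu'_i+\nu'_i).
\]
Let $S'$ be generated by $S$ and $v$. Then $S'\cap U$ has at most $r+1$ generators, and the image of $S'$ in $V/U$ has at most $r$. Hence
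\[
\sum_{i\le r}(\mu_i+\nu_i)+\mu_{r+1}=\dim S'\le\sum_{i\le r}(\mu'_i+\nu'_i)+\mu'_{r+1}.
\]
So the sequence $(\mu_1,\nu_1,\mu_2,\nu_2,\dots)$ is dominated by $(\mu'_1,\nu'_1,\mu'_2,\nu'_2,\dots)$. The matrix of values of the $\Theta_{\mu',\nu'}$ is therefore triangular with non-zero diagonal.

\emph{Step 3: the coefficients.}
By \eqref{eq:PsiPhi} and the first two steps, for every $q$ the $\Psi_{\alpha,\beta}$ form a basis of the span of the $\Phi_{w,i}$. For the standard inner product on $G\times V$,
\[
\langle\Phi_{w,i},\Phi_{w',i'}\rangle=\sum_{\mathcal F,\mathcal F'}|\mathcal F_i\cap\mathcal F'_{i'}|\cdot\#\{u:\pos(\mathcal F,u\mathcal F)=w,\ \pos(\mathcal F',u\mathcal F')=w'\}.
\]
Fix the relative position of $\mathcal F$ and $\mathcal F'$. Then $|\mathcal F_i\cap\mathcal F'_{i'}|$ is a fixed power of $q$, and the order of the stabilizer of the pair is a fixed polynomial in $q$. What remains is the number of quadruples $(\mathcal F,\mathcal F',u\mathcal F,u\mathcal F')$ with four prescribed relative positions. This is the trace on $\C[\cB]$ of a product of four Hecke operators, hence a polynomial in $q$.

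Thus all inner products of the $\Phi$'s and $\Psi$'s are given by elements of $\cQ$. The Gram determinant of the $\Psi_{\alpha,\beta}$ is non-zero at every prime power, so it is a unit of $\cQ$. Cramer's rule finishes the proof.
\end{proof}

\end{document}
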